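\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\FF{{\mathbb F}}
\def\cA{{\cal A}}\def\cL{{\cal L}}

\title{Cusped hyperbolic $3$-manifolds are virtually Anosov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every non-compact hyperbolic $3$-manifold of finite volume has a finite cover which fibres over the circle with trivial vertical tangent bundle, and we turn such fibrations into contact Anosov flows. As a consequence, every such manifold has a finite cover $N'$ with the following properties:
\begin{enumerate}
\item $N'$ is a JSJ piece of a closed manifold carrying a contact Anosov flow;
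\item infinitely many closed hyperbolic Dehn fillings of $N'$ carry contact Anosov flows;
\item $N'$ itself carries a complete contact Anosov flow of finite volume.
\end{enumerate}
\end{abstract}

\section{Introduction}

\subsection{Setting and aim of the paper}

B\'eguin, Bonatti and Yu \cite{BBY} start from two questions about Anosov flows in dimension three: which manifolds carry one, and how many can a given manifold carry? For closed hyperbolic manifolds, the number is now known to be finite \cite{BoCo,GL}. The existence question is much less understood, even up to finite covers (see \cite{Po}).

Many Anosov flows have been built on closed hyperbolic manifolds, by surgery \cite{FH,BBMY}, and on manifolds with hyperbolic JSJ pieces, by gluing \cite{BBY,Pa}. These constructions produce the manifold together with the flow. For instance, hyperbolic pieces are obtained in \cite{BBY,Pa} by removing periodic orbits from a pseudo-Anosov flow, and all the singular orbits have to be removed. If one starts instead from a given hyperbolic manifold, the virtual fibering theorem \cite{Ag1,Ag2,Wi} provides a pseudo-Anosov flow on a finite cover. But it gives no control on the singular orbits.

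In this paper we solve the virtual existence problem for all non-compact hyperbolic manifolds of finite volume. A \emph{cusped manifold} will be a compact connected oriented $3$-manifold with non-empty boundary, whose interior has a complete hyperbolic metric of finite volume. A \emph{contact Anosov flow} is an Anosov Reeb flow. On an open manifold, we require uniform hyperbolicity with respect to a complete metric.

\begin{theo}\label{t.main}
Every cusped manifold has a finite cover $N'$ such that:
\begin{enumerate}
\item $N'$ is a piece of the JSJ decomposition of a closed oriented $3$-manifold carrying a contact Anosov flow;
\item each boundary torus of $N'$ has an infinite set of slopes, such that every Dehn filling of all the tori along slopes from these sets carries a contact Anosov flow;
\item the interior of $N'$ carries a contact Anosov flow of finite volume, whose ends are locally modelled on the geodesic flow of a hyperbolic cusp.
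\end{enumerate}
\end{theo}

Thus, up to finite covers, nothing restricts the hyperbolic pieces of manifolds with transitive Anosov flows. By item 2 and Thurston's Dehn filling theorem, $N'$ is also a geometric limit of closed hyperbolic manifolds carrying contact Anosov flows.

The cusps are essential to our proof. We do not treat closed hyperbolic manifolds, and in item 1 the rest of the closed manifold cannot be prescribed.

\subsection{Framed fibrations}

A \emph{framing} of a fibration $N\to S^1$ is a trivialization of the plane bundle on $N$ tangent to the fibres. The fibration is \emph{framed} if it has one. Most of the paper is devoted to the following strengthening of the virtual fibering theorem.

\begin{theo}\label{t.framed}
Every cusped manifold has a finite cover which admits a framed fibration.
\end{theo}

The obstruction to a framing is the Euler class of the fibration, evaluated on closed surfaces. When this is non-zero, it stays non-zero in every finite cover. So one has to find new fibrations.

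Agol's proof \cite{Ag1} finds fibrations by perturbing a cohomology class in a tower of covers. Each perturbation cuts the \emph{guts}, that is, the part of the manifold which is not yet fibred. But each cover may create new closed surfaces, hence new equations for the Euler class. We need to run Agol's argument in such a way that all these equations hold at the end.

We first make some cusps \emph{horizontal}: after Dehn filling them, the manifold fibres and the cores lie in fibres (section~\ref{s.horizontal}). In the infinite cyclic cover, these cores bound many compact surfaces. The dual classes are \emph{local}, and they suffice to cut the guts (section~\ref{s.local}). Since they are local, they can be chosen independently at different heights. This lets us cancel the Euler class, first by a symmetry (section~\ref{s.symmetry}) and then by averaging (section~\ref{s.average}).

The cutting argument adapts that of Agol, in the form given by Friedl and Kitayama \cite{FK}. Averaging Euler classes along a cyclic cover is an idea of Liu \cite{Liu}, who used it for taut foliations. The control of homology in a tower of $p$-covers is in the spirit of \cite{BE}.

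\subsection{Building Anosov flows from framed fibrations}

Given a framed fibration, put a hyperbolic metric on each fibre. Let a unit vector field tangent to the fibres spin quickly as one moves along the base circle. The manifold then looks locally like the unit tangent bundle of a hyperbolic surface, and the vector field looks like the geodesic flow.

Write $s\in\RR/\ZZ$ for the fibration. We call a framing \emph{normalized} if each boundary torus has coordinates $(x,s)\in(\RR/\ZZ)^2$ in which the framing makes the angle $2\pi px$ with the outward normal, for some integer $p\neq0$ depending on the torus.

\begin{prop}\label{p.spin}
Let $N$ be a compact oriented $3$-manifold with a fibration, whose fibre is connected, with non-empty boundary and negative Euler characteristic. If the fibration has a normalized framing, then $N$ satisfies items 2 and 3 of Theorem~\ref{t.main}.
\end{prop}

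\subsection{Further applications}

Barbot and Fenley asked for examples of transitive Anosov flows with several hyperbolic pieces, and such examples were given in \cite{BBY}. The commensurability classes of the pieces can in fact be chosen freely.

\begin{coro}\label{c.pieces}
Let $N_1,\dots,N_k$ be cusped manifolds. There is a closed manifold carrying a contact Anosov flow, whose JSJ decomposition consists of one finite cover of each $N_i$ and one Seifert piece.
\end{coro}

Following Thurston \cite{Th}, an \emph{extended convergence group} is a group of homeomorphisms of $\RR$ which commute with the unit translation and act properly discontinuously on $\{a<b<c<a+1\}$.

\begin{coro}\label{c.convergence}
Every non-uniform lattice of $\mathrm{PSL}_2(\mathbb C)$ has a finite index subgroup isomorphic to an extended convergence group.
\end{coro}

\part{Proof of the fibering theorem~\ref{t.framed}}

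\section{Definitions and elementary properties}

Coefficients are rational unless stated otherwise. We identify $H^1(N)$ with $H_2(N,\partial N)$ and denote the Thurston norm by $\|\cdot\|$. A class in $H_1(N)$ is \emph{peripheral} if it comes from $H_1(\partial N)$. A class in $H^1(N)$ is \emph{interior} if it vanishes on $\partial N$. Thus a homology class is peripheral if and only if all interior classes vanish on it.

\subsection{Known results}

Let $N$ be a hyperbolic $3$-manifold of finite volume. We will use the following facts.
\begin{enumerate}
\item[(T1)] A finitely generated subgroup of $\pi_1N$ is geometrically finite or is a virtual fibre group. Geometrically finite subgroups are retracts of finite index subgroups (\cite{Ag2,Wi}; see \cite{AFW}). They are separable, and so are their double cosets \cite{MM}. So a compact subset of a geometrically finite cover embeds in an intermediate finite cover \cite{Sco}. One may also require that finitely many distinct elevations of boundary tori keep distinct images.
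\item[(T2)] Every non-zero class of $H^1(N)$ lies in the closure of a fibred cone in some finite cover \cite{Ag1,Ag2,Wi}.
\item[(T3)] The Thurston norm is multiplicative under finite covers, and singular surfaces do not lower it \cite{Ga1}.
\item[(T4)] Let $A,B\subset\pi_1N$ be geometrically finite, all maximal parabolic subgroups of $A$ having rank two. Then $J=A\cap B$ is finitely generated. It lies in finite index subgroups $A'\subset A$ and $B'\subset B$ which generate $A'*_JB'$ \cite[\S5]{BC}.
\item[(T5)] A geometrically finite subgroup without parabolic elements injects in the group of every sufficiently long orbifold Dehn filling \cite[\S4]{AGM}.
\end{enumerate}

By (T1), every cusped manifold has a finite cover in which \emph{each boundary torus injects in homology}. This property passes to further finite covers. From now on we assume that it holds.

We use sutured manifolds in the sense of Gabai \cite{Ga1}. Their boundary consists of $R_+$, $R_-$ and the sutures, which are annuli or tori. Finite covers of taut sutured manifolds are taut. A simply connected taut sutured manifold with $\chi(R_+)=\chi(R_-)$ is a product. Moreover:
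\begin{enumerate}
\item[(S1)] If $H$ is taut, every non-zero class of $H^1(H;\ZZ)$ is dual to an incompressible surface which gives a taut decomposition (\cite[Lemma 0.7]{Ga2}, \cite[Theorem 2.6]{Sch}).
\item[(S2)] There is no infinite sequence of connected taut sutured manifolds, each being a component of a taut decomposition of the previous one along a homologically non-trivial surface (\cite[\S4]{Ga1}, \cite[\S4]{Sch}; see \cite[\S3]{FK}).
\end{enumerate}

\subsection{Euler classes}

In Part I, all vector fields are non-singular and tangent to $\partial N$. For such a field $Z$, the outward normal trivializes $TN/\RR Z$ along $\partial N$. We denote by $e(Z)\in H_1(N)$ the Poincar\'e dual of the relative Euler class. It is natural under orientation-preserving diffeomorphisms, it lifts to finite covers by transfer, and $e(-Z)=-e(Z)$.

Suppose that $Z$ and $Z'$ agree outside disjoint compact submanifolds $H$. Then
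\begin{equation}\label{e.local}
e(Z')-e(Z)=\sum_H\delta_H ,
\end{equation}
where $\delta_H\in H^2(H,\partial H)=H_1(H)$ depends only on the restrictions of the two fields to $H$.

\begin{lemm}\label{l.euler}
If $Z$ is transverse to a fibration of $N$ and $e(Z)$ is peripheral, then a finite cover of $N$ has a framed fibration.
\end{lemm}

\begin{proof}
The Euler class of the vertical bundle in $H^2(N;\ZZ)$ vanishes on closed surfaces, so it is torsion. It is therefore the Bockstein of a class in $H^1(N;\ZZ/n)$ for some $n$. It dies in the associated cover.
\end{proof}

\subsection{Partial fibrations}

For a class $\alpha\in H^1(N)$ and a probability measure $\mu$ invariant under $Z$, we put $\alpha(\mu)=\int\omega(Z)\,d\mu$, where $\omega$ is any closed form representing $\alpha$.

\begin{defi}
A \emph{partial fibration} of $N$ is a triple $(Z,G,\alpha)$ as follows.
\begin{itemize}
\item $G$ is a disjoint union of $\pi_1$-injective taut sutured submanifolds, called the \emph{guts}. The field $Z$ enters $G$ along $R_-$, leaves along $R_+$, and is tangent to the sutures.
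\item The class $\alpha\in H^1(N)$ vanishes on $G$.
\item There is $c>0$ such that $\alpha(\mu)\geq c\,\mu(N\setminus G)$ for every invariant probability measure $\mu$ of every field which agrees with $Z$ outside $G$. The same holds after lifting the triple to any finite cover.
\end{itemize}
\end{defi}

Partial fibrations lift to finite covers. If $G$ is empty, then $Z$ is transverse to a fibration, by the theorem of Schwartzman and Fried \cite{Fr}.

Here is the basic example. Let $R$ be a norm-minimizing surface whose components have negative Euler characteristic, and whose boundary is coherently oriented on each torus. Take for $G$ the complement of a collar of $R$, take $Z$ transverse to $R$, and take $\alpha=[R]$.

A gut which is a product can be discarded, once $Z$ has been made vertical on it, because orbits then leave it in bounded time. The same applies to a product part split off from a gut by vertical annuli.

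Let $H$ be a gut and $\beta\in H^1(H;\ZZ)$ be non-zero. To \emph{cut $H$ along $\beta$}, choose a surface $F$ as in (S1). Isotope it so that it is positively transverse to $Z$ near the frontier of $H$, and make $Z$ positively transverse to $F$ near $F$. Remove a collar of $F$ from $H$, and trim the corners so that the field is tangent to the new sutures. The resulting pieces are taut, so $\chi(R_+)=\chi(R_-)$ for each of them, and the field extends over them. These pieces are the new guts. They are $\pi_1$-injective and $\beta$ vanishes on them. Cutting along the zero class means doing nothing.

\begin{lemm}\label{l.cut}
Let $(Z,G,\alpha)$ be a partial fibration and $\beta\in H^1(N;\ZZ)$. Cut every gut along the restriction of $\beta$, in any way, to obtain $Z'$ and $G'$. Then $(Z',G',n\alpha+\beta)$ is a partial fibration for $n$ large.
\end{lemm}

\begin{proof}
Represent $\beta$ by a closed form which, on $G$, is a Thom form supported in the collars of the cutting surfaces. Let $Z''$ agree with $Z'$ outside $G'$, let $\mu$ be invariant under $Z''$, and put $I=\int_G\beta(Z'')\,d\mu\geq0$. Then $\beta(\mu)\geq I-C\mu(N\setminus G)$ for some constant $C$.

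Within bounded time, forwards or backwards, the orbit of a point of $G\setminus G'$ either crosses one of the collars or spends a definite time outside $G$. Hence $\mu(G\setminus G')\leq C'(I+\mu(N\setminus G))$. For $nc\geq C+1$ we get
$$(n\alpha+\beta)(\mu)\geq I+\mu(N\setminus G)\geq (C'+1)^{-1}\mu(N\setminus G').$$
The same constants work in finite covers.
\end{proof}

\section{Making cusps horizontal}\label{s.horizontal}

\begin{defi}
A \emph{horizontal structure} on a cusped manifold $N$ consists of a hyperbolic Dehn filling $\widehat N$ of a non-empty set of boundary tori, and a fibration of $\widehat N$ with connected fibres, such that the core of each filling solid torus lies in a fibre.
\end{defi}

Horizontal structures lift to the covers of $N$ induced by finite covers of $\widehat N$. The aim of this section is the following result.

\begin{prop}\label{p.horizontal}
Every cusped manifold has a finite cover with a horizontal structure.
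\end{prop}

\subsection{A core on a norm-minimizing surface}

We measure slopes on disjoint cusp neighbourhoods, fixed in $N$ and lifted to its covers. Fillings along slopes longer than $2\pi$ are hyperbolic.

\begin{lemm}\label{l.triangle}
There are a finite cover $N_1$ of $N$, and a filling $\widehat N_1$ of one of its boundary tori along a slope longer than $2\pi$, with core $L$, such that:
\begin{enumerate}
\item $L$ lies on a connected norm-minimizing surface with negative Euler characteristic, whose class we denote by $w$;
\item there are classes $w_+,w_-$ with $w_+(L)>0>w_-(L)$, such that the Thurston norm of $\widehat N_1$ is linear on the triangle spanned by $w,w_+,w_-$.
\end{enumerate}
\end{lemm}

\begin{proof}
We build a complex in which the norm can be computed, and then realize it as a retract of a filled finite cover.

\medskip\noindent\emph{Step 1: two surfaces attached to a torus.}
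By \cite{CF}, every slope is the boundary slope of an immersed quasi-Fuchsian surface. Choose two such surfaces $F$ and $B$, with boundary circles $l$ and $\mu$ which are independent in one peripheral subgroup.

Attach to each boundary circle of $F$ its own torus, covering a boundary torus of $N$ and very long in the direction transverse to that circle. For $l$, take the torus with group $\langle l,\mu^r\rangle$, with $r$ large. By the convex combination theorem \cite{BC}, the resulting complex is $\pi_1$-injective and embeds in the corresponding cover. Its group is geometrically finite, and its maximal parabolic subgroups are those of the tori.

Let $\cA$ be the double cover made of two copies $F^+,F^-$ of $F$ with their tori, joined along a single torus $T$ with group $\langle l,m\rangle$, where $m=\mu^{2r}$. By (T1), we may replace $N$ by a finite cover in which $\cA$ is embedded, its tori being boundary tori. We replace $B$ by its elevation with boundary circle $m$.

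Apply (T4) to $\pi_1\cA$ and $\pi_1B$, obtaining $J$, $A'$ and $B'$. Note that $J\cap\pi_1T=\langle m\rangle$. By M.~Hall's theorem we may shrink $B'$ so that $B'=J*E$, with $E$ free. Then $A'*_JB'=A'*E$. From now on, $B$ denotes the surface with group $B'$.

\medskip\noindent\emph{Step 2: an arc which avoids $B$.}
Let $\cA_J$ be the cover of $\cA$ with group $J$. Choose a compact connected subcomplex $K$ which carries $J$ and contains the circle $m$. We also ask that $K$ meets the finitely many elevations of tori which are not simply connected.

The elevation of $T$ containing $m$ is an open annulus. Elevations of $F^+$ and $F^-$ are attached to it along two lines. Their groups are finitely generated, so far along these lines they contain half-planes disjoint from $K$. We can therefore choose a circle $m'$ parallel to $m$, and arcs $a^\pm$ in the two elevations joining $m'$ to other boundary lines $\lambda^\pm$, so that $m'$, $a^\pm$ and $\lambda^\pm$ are disjoint from $K$. Since $K$ carries the fundamental group, $\lambda^\pm$ separates $K$ from the elevation of a torus attached along $\lambda^\pm$.

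By (T1), there is a finite cover of $\cA$, with group between $J$ and $A'$, in which $K\cup m'\cup a^\pm$ embeds, and in which the elevations of tori met by this set remain distinct. Delete from this cover the two tori at the far ends of $a^\pm$, keeping the surfaces attached to them. Keep the component containing $K$, and wedge it at a point of $K$ with a rose with group $E$. We obtain a complex $Y^\circ$ whose group embeds in $A'*E\subset\pi_1N$.

Fill the torus $T_1\supset m$ of $Y^\circ$ along $m$, and call the result $Y$. It is aspherical. The two surfaces attached to $T_1$, joined by an annulus containing the core, form a connected oriented surface $W$. Collapse the solid torus onto this annulus. Then $a^+\cup m'\cup a^-$ becomes a proper arc $a$ of $W$, which crosses the core once and whose ends lie on two free boundary circles. The surface $B$, with $m$ capped by a disc, maps to $Y\setminus a$.

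Let $Y'$ be the double cover of $Y$ dual to $a$. It contains a connected double cover $W'$ of $W$, and two lifts $B_1,B_2$ of the capped surface. Each $B_i$ has intersection number $1$ with the lifted core.

\medskip\noindent\emph{Step 3: the norm in $Y'$.}
For $s\in\QQ$, consider maps $R\to Y$ of compact oriented surfaces which represent $n([W]+s[B])$ relative to the boundary circles of $W$ and of the capped surface $B$. We ask that $\partial R$ covers these circles, all components over a given circle having the same orientation. Let $h(s)$ be the infimum of $\chi_-(R)/n$, where $\chi_-$ is Thurston's complexity. Define $h'(s_1,s_2)$ in the same way for the class $[W']+s_1[B_1]+s_2[B_2]$ in $Y'$. We claim that
\begin{equation}\label{e.split}
h'(s_1,s_2)=h(s_1)+h(s_2),\qquad h(0)=|\chi(W)|.
\end{equation}

Make $R\to Y$ transverse to $a$. Circles in the preimage of $a$ can be removed by compression. By the condition on orientations, what remains is $n$ arcs, each running from one end of $a$ to the other. The same holds over each lift of $a$ in $Y'$. Cutting along these arcs and regluing turns a surface over $Y'$ into two surfaces over $Y$, and conversely. The total Euler characteristic is unchanged, no discs appear, and spheres can be discarded. This proves the first equality.

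For the second one, collapse the rose, and cut $R$ along the preimage of the essential circles $\partial W$. The part lying over $W$ has degree $n$, so $\chi_-(R)\geq n|\chi(W)|$.

\medskip\noindent\emph{Step 4: back to manifolds.}
By (T1), there is a finite cover $N_1$ whose group retracts onto the group of the double cover of $Y^\circ$. The double cover of $T_1$ is a boundary torus of $N_1$. Fill it along $m$ to get $\widehat N_1$. The retraction descends to a map $\rho:\widehat N_1\to Y'$, which is a homotopy left inverse of $Y'\to\widehat N_1$.

The remaining boundary circles of $W'$, $B_1$ and $B_2$ lie on unfilled tori. Indeed, by the retraction, a circle lying on the filled torus would be conjugate into $\pi_1T_1$ in $\pi_1Y^\circ$. This is not so for the circles of $W$, which lie on other tori of the finite cover of $\cA$. A circle of $B$ with this property would be conjugate in $B'$ into $J$. It would then be conjugate in $J$ into an elevation of $T_1$ met by $K$. The only such elevation is the annulus containing $m$, so the circle would be $m$.

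So we obtain classes $w,b_1,b_2\in H^1(\widehat N_1)$, and we claim that
$$\|w+s_1b_1+s_2b_2\|=h'(s_1,s_2).$$
The inequality $\leq$ follows from (T3). Conversely, take a surface of $\widehat N_1$ in a multiple of this class. Its boundary is homologous in $\partial\widehat N_1$ to the prescribed combination of circles. The boundary groups are abelian. So covers of the surface can be completed inside $\partial \widehat N_1$ to surfaces with the prescribed boundary and relative class, at a cost negligible compared with their degree (see \cite[Chapter 2]{Ca}). Composing with $\rho$ gives the inequality $\geq$.

The surface $W'$ is embedded, as it consists of elevations of the disjoint surfaces $F^\pm$ and an annulus containing the core $L$. By (\ref{e.split}) it is norm-minimizing. By (\ref{e.split}) again, $h$ is piecewise linear and the norm is linear on the triangle with vertices $w$, $w_+=w+\varepsilon b_1$ and $w_-=w-\varepsilon b_2$, for $\varepsilon>0$ small.
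\end{proof}

\subsection{Proof of Proposition~\ref{p.horizontal}}

By (T2), there is a finite cover $\widehat N_2$ of $\widehat N_1$ in which the barycentre of the triangle lies in the closure of a fibred cone. The norm is linear on the triangle, so the closed cone contains the whole triangle. Let $L_0$ be a component of the preimage of $L$. Classes of the open cone take both signs on $L_0$. So it contains a rational class $\eta$ with $\eta(L_0)=0$.

Let $W_2$ be the preimage of the surface given by item 1. It is taut and its class lies in the closed cone. The strong transverse surface theorem \cite[Theorem A]{LMT} says that such a surface is transverse, up to isotopy, to a dynamic blow-up of the suspension flow of the cone. This flow has a cross section dual to a multiple of $\eta$. After smoothing, we get a field $Z$ positively transverse to $W_2$, and a closed form in the class $\eta$, still denoted by $\eta$, with $\eta(Z)>0$.

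The components of the preimage of $L$ are disjoint curves on $W_2$. Choose a function $u$, supported near $W_2$, such that the restriction of $\eta+du$ to each of these curves is either nowhere zero or identically zero. Let $\omega$ be a Thom form of $W_2$ which vanishes on $TW_2$, with $\omega(Z)\geq0$ everywhere and $\omega(Z)>0$ on the support of $u$.

For $n$ large, $\eta+du+n\omega$ is positive on $Z$, so it defines a fibration. Each of our curves is transverse to this fibration or lies in a fibre, and $L_0$ lies in a fibre. Drill out the transverse ones. What remains fibres, and it is a filling of a finite cover of $N$ along slopes longer than $2\pi$. This is a horizontal structure. \hfill$\Box$

\section{Cutting the guts along local classes}\label{s.local}

In this section $N$ has a horizontal structure, with fibre $\Sigma$. The monodromy is pseudo-Anosov. The infinite cyclic cover of $\widehat N$ is $\Sigma\times\RR$, and we call the second coordinate the \emph{height}. The cores lift to a family $\cL$ of curves of constant height. The exterior $N^\infty$ of $\cL$ covers $N$. We fix $t\in\pi_1\widehat N$ raising the height by $1$. A gut is \emph{horizontal} if it lifts homeomorphically to $N^\infty$.

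Fix a large integer $n$. Let $\Pi=\pi_1\Sigma$, and let $\overline\Pi$ be the quotient of $\Pi$ by the $n$-th powers of the boundary loops. This is a hyperbolic orbifold group. A horizontal gut is \emph{negligible} if its group has trivial image in $\overline\Pi$.

\subsection{A tower of covers of the fibre}

\begin{lemm}\label{l.tower}
There are finite index subgroups $\Pi\supset\Pi_0\supset\Pi_1\supset\cdots$, normal in $\pi_1\widehat N$, with the following properties. Let $\Sigma_i$ be the cover with group $\Pi_i$, and let $\cL_i\subset\Sigma_i\times\RR$ be the preimage of $\cL$.
\begin{enumerate}
\item $\Pi_{i+1}$ consists of the loops of $\Sigma_i$ whose intersection number with the projection of every curve of $\cL_i$ is divisible by $3$.
\item $\bigcap_i\Pi_i$ is the kernel of $\Pi\to\overline\Pi$.
\end{enumerate}
\end{lemm}

\begin{proof}
Since $N$ is hyperbolic, a curve of $\cL$ is essential and non-peripheral in $\Sigma$. So it fills $\Sigma$ together with one of its iterates under the monodromy. Put these two curves in minimal position, and lift them to the universal cover of the orbifold. Each complementary region has at least four sides. So the lifts, which we call \emph{walls}, are the hyperplanes of a CAT(0) square complex on which $\overline\Pi$ acts properly and cocompactly.

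Call two disjoint walls \emph{adjacent} if no third wall separates them. Double cosets of cyclic subgroups of surface groups are separable \cite{Ni}. As in \cite{HW}, this gives a torsion-free characteristic subgroup $\overline\Pi_0$ of finite index such that:
\begin{itemize}
\item distinct $\overline\Pi_0$-translates of a wall are disjoint;
\item if $h$ and $k$ are adjacent, then no $\overline\Pi_0$-translate of $k$ meets $h$.
\end{itemize}
Let $\Pi_0$ be its preimage in $\Pi$, and define the $\Pi_i$ by item 1. They are normal in $\pi_1\widehat N$ and contain the kernel of $\Pi\to\overline\Pi$. We must show that their images $\overline\Pi_i$ have trivial intersection.

Let $\sigma_i$ be the least number of walls separating two distinct walls of one $\overline\Pi_i$-orbit. Consider $h\neq\gamma h$ with $\gamma\in\overline\Pi_{i+1}$. These two walls are not adjacent, so some wall $k$ adjacent to $h$ separates them. Take a generic point $x\in h$. No $\overline\Pi_i$-translate of $k$ meets $h$ or $\gamma h$. So the translates which separate $x$ from $\gamma x$ also separate $h$ from $\gamma h$. Their signed number is divisible by $3$, so there are at least two of them. Any wall separating these two also separates $h$ from $\gamma h$. Hence $\sigma_{i+1}\geq\sigma_i+2$.

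Now let $\gamma\neq1$ lie in all the $\overline\Pi_i$, and let $x$ be a vertex. The walls separating $x$ from $\gamma x$ form a finite non-empty set. For $i$ large they lie in distinct $\overline\Pi_i$-orbits, since $\sigma_i\to\infty$. Then $\gamma$ has intersection number $\pm1$ with a curve of $\cL_i$. This contradicts $\gamma\in\overline\Pi_{i+1}$.
\end{proof}

Let $N_i^\infty$ be the exterior of $\cL_i$ in $\Sigma_i\times\RR$, and let $D_i=\Pi/\Pi_i$. The deck group of $N_i^\infty\to N$ is $D_i\rtimes\langle t\rangle$. We put $N_i^p=N_i^\infty/\langle t^p\rangle$.

\subsection{Local classes}

For $j\in\ZZ$, let $V_{i,j}$ be the second homology of $\Sigma_i\times[j-r_i,j+r_i]$ relative to the curves of $\cL_i$ which it contains. This space has finite dimension and is invariant under $D_i$. By intersection, its elements define classes in $H^1(N_i^\infty)$, which we call \emph{local classes}. They vanish near $\partial\Sigma_i\times\RR$.

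\begin{lemm}\label{l.local}
Given $h_0>0$, one can choose $r_i$ so that every loop of $N_i^\infty$ with heights in $[j-h_0,j+h_0]$, on which $V_{i,j}$ vanishes, lifts to a loop of $N_{i+1}^\infty$.
\end{lemm}

\begin{proof}
The curves of $\cL_i$ span a $t$-invariant subspace $U$ of $H_1(\Sigma_i)$. By the Cayley--Hamilton theorem, the curves in any sufficiently long interval of heights already span $U$.

So, for $r_i$ large, every curve $c$ of $\cL_i$ is homologous to a combination of curves with heights in $[j-r_i,j-h_0)$. It is also homologous to a combination of curves with heights in $(j+h_0,j+r_i]$. The annulus $c\times[j-h_0,j+h_0]$ thus extends to a cycle of $V_{i,j}$. Hence the projection of the loop has intersection number zero with $c$.
\end{proof}

\subsection{The cutting procedure}

Let $\epsilon=\pm1$. Consider a partial fibration $(Z,G,\alpha)$, of $N$ if $\epsilon=1$, and of $N^\infty/\langle t^2\rangle$ if $\epsilon=-1$. We assume that each gut is horizontal or is a collar of an unfilled torus. We also assume that $t$ preserves the union of the horizontal guts, and that $t_*Z=\epsilon Z$ there.

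The group $D_k\rtimes\langle t\rangle$ acts on sequences $g=(g_j)_{j\in\ZZ}$ of elements of $D_k$ by
$$(d\cdot g)_j=dg_j\quad(d\in D_k),\qquad (t\cdot g)_j=tg_{j-1}t^{-1}.$$

\begin{prop}\label{p.procedure}
There are an integer $k$, a power $q$ of $3$, and for each $g\in D_k^\ZZ$ a field $Z_g$ on $N_k^\infty$, with the following properties.
\begin{enumerate}
\item $Z_g$ is the lift of $Z$ outside the preimage of the horizontal guts. On a component of this preimage, it depends only on the $g_j$ for which $j$ is within a fixed distance of the heights of that component.
\item On this preimage, $d_*Z_g=Z_{d\cdot g}$ for $d\in D_k$, and $(t^q)_*Z_g=\epsilon Z_{t^q\cdot g}$.
\item If $t^p\cdot g=g$ with $p$ a multiple of $2q$, then $Z_g$ descends to the field of a partial fibration of $N_k^p$. Each of its guts is negligible or is a lift of one of the collars.
\end{enumerate}
\end{prop}

\begin{proof}
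Choose $h_0$ so that each lifted horizontal gut has its heights in some interval $[j-h_0,j+h_0]$. Take the $r_i$ from Lemma~\ref{l.local}. Choose increasing powers $q_i$ of $3$ with $q_i>2r_i+2h_0$, and a basis $(v_{i,l})_l$ of $V_{i,0}$ made of integral classes.

We proceed in rounds $i=0,1,\dots$, round $i$ taking place in $N_i^\infty$. It uses only the image of $g$ in $D_i^\ZZ$. We run through the pairs $(\rho,l)$, with $\rho\in\ZZ/q_i$, in a fixed order. For each pair we cut all the current guts along
$$\beta_{i,\rho,l}=\sum_{j\equiv\rho\ (q_i)}\epsilon^j\,g_j\,t^jv_{i,l}.$$
At the end of the round we lift everything to $N_{i+1}^\infty$.

These classes vanish on the collars, and a horizontal gut meets the support of at most one term of each sum. For fixed $j$, the $g_jt^jv_{i,l}$ form a basis of $V_{i,j}$. So at the end of round $i$, all the $V_{i,j}$ vanish on all the horizontal guts. By Lemma~\ref{l.local}, \emph{these guts lift homeomorphically to $N_{i+1}^\infty$}.

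Each cut involves choices. By induction, the gut to be cut and the class on it are determined by the restriction of $g$ to a bounded window of heights. The group $D_i\rtimes\langle t^{q_i}\rangle$ acts freely on the pairs formed by a gut and such a restriction. Here $t^{q_i}$ multiplies the field, the coorientations and the class by $\epsilon$, since $q_i$ is odd. We make the choices for one pair in each orbit, and transport them to the others. If we stop on reaching $N_k^\infty$ and put $q=q_k$, this gives items 1 and 2.

If $g$ is periodic as in item 3, all the classes and cuts, lifted to $N_k^\infty$, descend to $N_k^p$. Lemma~\ref{l.cut} shows that we obtain a partial fibration.

It remains to find $k$ such that, for every $g$, all the horizontal guts which reach $N_k^\infty$ are negligible. Up to deck transformations, only finitely many guts occur in a given round as $g$ varies. Pieces of negligible guts are negligible. If there were no such $k$, K\"onig's lemma would give an infinite sequence of non-negligible guts, one in each round, each obtained from the previous one by cuts and a homeomorphic lift. By (S2), only finitely many of these cuts are non-trivial. So a single gut lifts homeomorphically to every later $N_i^\infty$. By Lemma~\ref{l.tower} it is negligible, which is a contradiction.
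\end{proof}

\section{Cancelling the Euler class by a symmetry}\label{s.symmetry}

The purpose of this section is to prove the following intermediate form of Theorem~\ref{t.framed}.

\begin{prop}\label{p.symmetry}
Every cusped manifold has a finite cover $N'$, with a horizontal structure and a partial fibration $(Z,G,\alpha)$, such that:
\begin{enumerate}
\item $e(Z)$ is peripheral;
\item the guts are horizontal, and their groups contain no parabolic element;
\item in each finite cyclic cover of $N'$ defined by the fibration of $\widehat{N'}$, all interior classes vanish on the lifts of the guts.
\end{enumerate}
\end{prop}

\subsection{A partial fibration with horizontal guts}

We start from Proposition~\ref{p.horizontal} and pass to further covers of $\widehat N$. We may assume that some core is non-separating in the fibre. A power of the monodromy lifts to the double cover of the fibre dual to this core. So we may assume that $\Sigma\times\{0\}$ contains exactly two curves of $\cL$, whose union $c$ divides it into two homeomorphic connected halves $P^+$ and $P^-$. Any other curves of $\cL$ at this height are first pushed slightly up.

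For $\nu\geq1$, consider in $N^\infty/\langle t^{2\nu}\rangle$ the oriented surface
$$S=(P^+-P^-)-t^\nu(P^+-P^-).$$

\begin{lemm}\label{l.taut}
For $\nu$ large, $\|[S]\|=2|\chi(\Sigma)|$.
\end{lemm}

\begin{proof}
Let $F$ be an incompressible norm-minimizing surface in this class, so that $|\chi(F)|\leq2|\chi(\Sigma)|$. After tubing together boundary curves of opposite orientations, we may assume that $\partial F=\partial S$.

Cut $F$ along its accidental parabolic curves. Each piece is homotopic to a pleated surface. By Thurston's bounded diameter lemma, it is homotopic to a map of bounded diameter which sends boundary to boundary, with a bound independent of $\nu$. The tori around the curves of $\cL$ also have bounded diameter. So if we cut $F$ only along the curves homotopic into unfilled tori, the pieces still have bounded diameter. For $\nu$ large, each piece lifts to $N^\infty$, and none meets two of the curve systems $t^{j\nu}c$, $j\in\ZZ$.

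Let $F_0$ be the union of the pieces which meet $c$, and project it to $\Sigma$. Its boundary consists of $2c$ and of loops in $\partial\Sigma$. So its degrees over $P^+$ and $P^-$ are $d+2$ and $d$, for some $d$. Straightening in a hyperbolic metric for which $c$ and $\partial\Sigma$ are geodesic, and comparing areas, we get
$$|\chi(F_0)|\geq(|d+2|+|d|)\,|\chi(P^+)|\geq|\chi(\Sigma)|.$$
The same holds for the pieces which meet $t^\nu c$.
\end{proof}

Fix a tower as in Lemma~\ref{l.tower}. It is unchanged when $\widehat N$ is replaced by a cyclic cover, that is, when $t$ is replaced by a power. We may therefore assume that:
\begin{itemize}
\item Lemma~\ref{l.taut} holds with $\nu=1$;
\item $t$ preserves each boundary component of $\Sigma$;
\item $t$ acts trivially on $H_1(\Sigma_0;\FF_3)$.
\end{itemize}

Remove from $N^\infty/\langle t^2\rangle$ a collar of $S$ and collars of the unfilled tori. Two slabs $X$ and $tX$ remain, and both are horizontal. Their frontier $R$ consists of copies of $P^\pm$, cooriented by $S$, and of vertical annuli parallel to the unfilled tori. Since $t$ preserves each boundary circle of $\Sigma$, the two surfaces at the ends of such an annulus both point into the slab, or both point out of it. So the coorientation extends to $R$. This surface represents $2[S]$, and it is norm-minimizing by Lemma~\ref{l.taut}.

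Take the partial fibration defined by $R$, and discard the product $S\times I$. The remaining guts are $X$, $tX$, and the collars of the unfilled tori. The annular sutures of these collars are parallel to $\partial\Sigma$. Since $t$ reverses the coorientation of $R$, we can choose the field so that $t_*Z=-Z$ outside these collars.

\subsection{Proof of Proposition~\ref{p.symmetry}}

Apply Proposition~\ref{p.procedure} with $\epsilon=-1$ and the constant sequence $g_j=1$. We obtain a partial fibration of $N'=N_k^{2q}$, whose field we call $Z$. The involution $\tau=t^q$ of $N'$ preserves the orientation, and $\tau_*Z=-Z$ outside the collars. By (\ref{e.local}), the class $e(Z)+\tau_*e(Z)$ is peripheral.

We claim that $\tau$ fixes every interior class of $N'$. The group $\Pi_0/[\Pi_k,\Pi_k]\Pi_k^3$ is a finite $3$-group, and $t$ acts trivially on its Frattini quotient $H_1(\Sigma_0;\FF_3)$. So the order of $t$ on this group is a power of $3$. Hence $t$ is unipotent on $H_1(\Sigma_k;\FF_3)$, and $-1$ is not an eigenvalue of $t^q$ on $H^1(\Sigma_k)$. Every class of $\Sigma_k$ fixed by $t^{2q}$ is thus fixed by $t^q$. By the Wang sequence, the involution $\tau$ acts trivially on $H^1(\widehat{N'})$. Interior classes of $N'$ extend to $\widehat{N'}$, so the claim follows.

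For $\gamma$ interior we now have $2\gamma(e(Z))=\gamma(e(Z)+\tau_*e(Z))=0$. So $e(Z)$ is peripheral.

A loop in a negligible gut lifts to $N_k^\infty$. There it is a product of conjugates of meridians of $\cL_k$ and of boundary circles of $\Sigma_k$. So its homology class is peripheral in every finite cyclic cover of $N'$. This is item 3 for the negligible guts.

Finally, recall that each boundary torus injects in homology. Choose an integral class of $N'$ which is non-zero on every boundary circle of $\Sigma_k$, and cut along it. In a collar we use vertical annuli. Their boundaries cross the annular sutures, so the pieces are solid tori with two longitudinal sutures. These are products and we discard them. Then cut successively along the elements of a basis of $H^1(N';\ZZ)$.

The remaining guts lie in negligible ones. They are null-homologous, so their groups contain no parabolic element. All the changes took place in guts with peripheral homology, so the Euler class is still peripheral by (\ref{e.local}). \hfill$\Box$

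\section{Averaging, and proof of Theorem~\ref{t.framed}}\label{s.average}

Let $N'$ and $(Z,G,\alpha)$ be given by Proposition~\ref{p.symmetry}. The remaining guts are invisible to the tower that we have used. We change the filling to make them visible, and cut again. We can no longer rely on the symmetry $\tau$, and we replace it by an average over a deck group.

\subsection{Changing the horizontal structure}

On each filled torus, let $m$ be the filling slope and $l$ the slope given by the fibre containing the core. Replacing $m$ by $m+jl$ composes the monodromy with Dehn twists, and the new cores still lie in fibres. For $j$ large the new filling is hyperbolic. So it is another horizontal structure on $N'$, with the same infinite cyclic cover.

The groups of the guts contain no parabolic element, so they are geometrically finite by (T1). By (T5), for $j$ and $n$ large they inject in the group $\overline\Pi$ of the new horizontal structure. From now on, the notation of section~\ref{s.local} refers to this structure.

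Apply Proposition~\ref{p.procedure} with $\epsilon=1$, and write $D=D_k$. A negligible gut is now simply connected, hence a product, and we discard it. We make the field vertical on these products by choices which are local and equivariant, as in the proof of that proposition. Thus, \emph{for every periodic sequence $g$, the field $Z_g$ is transverse to a fibration of $N_k^p$}.

\subsection{Choosing the sequence}

Choose a multiple $Q$ of $2q$ such that:
\begin{itemize}
\item $t^Q$ commutes with $D$;
\item every eigenvalue of $t$ on $H^1(\Sigma_k)$ which is a root of unity has order dividing $Q$;
\item $Q$ is much larger than the windows in item 1 of Proposition~\ref{p.procedure}.
\end{itemize}
An Eulerian circuit in the complete directed graph on $D$, with loops, gives a cyclic word of length $|D|^2$ in which every ordered pair of elements of $D$ occurs exactly once as two consecutive letters. Repeat each letter $Q$ times. This gives a sequence $g$ invariant under $t^p$, where $p=|D|^2Q$.

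\begin{lemm}\label{l.average}
The class $e(Z_g)\in H_1(N_k^p)$ is peripheral.
\end{lemm}

\begin{proof}
The lift of $Z$ has peripheral Euler class. By (\ref{e.local}), it is enough to show that $\delta=\sum_H\delta_H$ is peripheral, where $H$ runs over the components of the preimage of $G$ in $N_k^p$.

Let $\gamma$ be an interior class of $N_k^p$, and let $\pi:N_k^p\to N_k^Q$ be the projection. The class $\gamma$ extends to the filled manifold, which is the mapping torus of $t^p$ on $\Sigma_k$. By the choice of $Q$, the maps $t^p$ and $t^Q$ fix the same classes in $H^1(\Sigma_k)$. So $\gamma=\pi^*\gamma_1$ for an interior class $\gamma_1$ of $N_k^Q$.

The group $D$ acts on $N_k^Q$, and we claim that it fixes $\pi_*\delta$. Assign each $H$ to the junction between two blocks of $g$ which is nearest to its lowest point, taking the lower junction in case of a tie. The field on $H$ depends only on the two letters $(u,u')$ at this junction. So the components assigned to a junction contribute to $\pi_*\delta$ a class $\Delta(u,u')$. By item 2 of Proposition~\ref{p.procedure}, this class does not depend on the position of the junction, and $\Delta(du,du')=d_*\Delta(u,u')$ for $d\in D$. Each pair occurs once, so
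$$\pi_*\delta=\sum_{(u,u')\in D\times D}\Delta(u,u'),$$
and this sum is invariant under $D$.

Let $\overline\gamma$ be the average of $\gamma_1$ over $D$. Then $\gamma(\delta)=\gamma_1(\pi_*\delta)=\overline\gamma(\pi_*\delta)$. The class $\overline\gamma$ is pulled back from an interior class of $N_k^Q/D$, which is the $Q$-fold cyclic cover of $N'$. By item 3 of Proposition~\ref{p.symmetry}, it vanishes on the preimage of $G$. Hence $\gamma(\delta)=0$.
\end{proof}

Theorem~\ref{t.framed} follows from Lemmas~\ref{l.average} and~\ref{l.euler}. \hfill$\Box$

\part{Applications of the fibering theorem~\ref{t.framed}}

\section{Spinning the geodesic flow: proof of Proposition~\ref{p.spin}}

We will build a coframe which almost satisfies the structure equations of a negatively curved surface. Hyperbolicity then follows from a quadratic form argument, in the tradition of \cite{HT,FH}.

\subsection{The coframe}

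Choose a smooth family of complete hyperbolic metrics of finite area on the fibres of the interior of $N$. Each end has coordinates $(x,s,y)\in(\RR/\ZZ)^2\times[0,\infty)$, in which the metric of the fibres is $dy^2+f(y)^2dx^2$ with $f(y)=e^{-y}$. Choose a field $Z$ with $ds(Z)=1$, equal to $\partial_s$ in the ends.

The framing gives $1$-forms $e_1,e_2$ which are orthonormal on the fibres and vanish on $Z$. Since it is normalized, we may assume that in each end
$$e_1+ie_2=e^{-2\pi ipx}(dy+if\,dx).$$
Let $A$ be a $1$-form which restricts to the Levi-Civita form of this coframe on each fibre, and which equals $2\pi p\,dx+f'dx$ in the ends. For a large integer $T$, prime to all the integers $p$, put
$$\eta_1+i\eta_2=e^{-2\pi iTs}(e_1+ie_2),\qquad\Theta=A+2\pi T\,ds .$$
This is a coframe for $T$ large. Let $(X,H,Y)$ be the dual frame. Consider the equations
\begin{equation}\label{e.structure}
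d\eta_1=\Theta\wedge\eta_2,\qquad d\eta_2=-\Theta\wedge\eta_1,\qquad d\Theta=\kappa\,\eta_1\wedge\eta_2 .
\end{equation}
In the ends they hold exactly, with $\kappa=f''/f=1$. Elsewhere they hold with $\kappa=1$, up to terms $ds\wedge\sigma$. Here $\sigma$ is a $1$-form depending smoothly on the point and on $Ts\in\RR/\ZZ$.

Call a function \emph{small} if it vanishes in the ends and has the form $T^{-1}\phi(\,\cdot\,,Ts,T^{-1})$, with $\phi$ smooth up to $T^{-1}=0$. Write $A=A_1\eta_1+A_2\eta_2+A_0\,ds$. Then
$$ds=\frac{\Theta-A_1\eta_1-A_2\eta_2}{2\pi T+A_0}.$$
So the error terms in (\ref{e.structure}) have small coefficients in our coframe. The same formula shows that the derivatives of $Ts$ along $X,H,Y$ are smooth functions of the point, of $Ts$ and of $T^{-1}$. Hence the derivatives of a small function along $X,H,Y$ are small.

\subsection{Hyperbolicity}

For $T$ large, $\eta_1$ is a contact form. Its Reeb field is $R=X+u_1H+u_2Y$, with $u_1,u_2$ small. By Cartan's formula and (\ref{e.structure}),
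$$L_R\eta_2=\Theta,\qquad L_R\Theta=\kappa\,\eta_2,$$
up to forms with small coefficients. On the invariant plane field $\ker\eta_1$, the quadratic form $\eta_2\Theta$ has signature $(1,1)$, and
\begin{equation}\label{e.cone}
L_R(\eta_2\Theta)\geq\tfrac12\left(\Theta^2+\kappa\,\eta_2^2\right)
\end{equation}
for $T$ large. A flow with such a uniformly increasing quadratic form is Anosov (see \cite{Wo}).

All the estimates are uniform for the metric $\eta_1^2+\eta_2^2+\Theta^2$, which is complete and has finite volume. In the ends, (\ref{e.structure}) are the structure equations of $\mathrm{PSL}_2(\RR)$, and $R$ is the geodesic field. This proves item 3.

\subsection{Closing the ends}

Keep $T$ fixed and consider one end. Put $\theta=2\pi(px+Ts)$, so that
$$\eta_1+i\eta_2=e^{-i\theta}(dy+if\,dx),\qquad\Theta=d\theta+f'dx .$$
For \emph{any} positive function $f(y)$, these forms are a coframe satisfying (\ref{e.structure}) with $\kappa=f''/f$.

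Since $p$ and $T$ are coprime, there are infinitely many slopes $m=(m_1,m_2)$ with $pm_1+Tm_2=1$ and $m_1>2\pi$. Choose one. As $2\pi/m_1<1$, there is a function $f$ on an interval $[0,y_0]$ such that:
\begin{itemize}
\item $f=e^{-y}$ near $0$, and $f>0$ and $f''>0$ on $[0,y_0)$;
\item $f=\frac{2\pi}{m_1}\sinh r$ near $y_0$, where $r=y_0-y$.
\end{itemize}
Truncate the end at $y_0$, and collapse the circles of slope $m$ in the last torus. This is the Dehn filling along $m$.

Let $\psi\in\RR/\ZZ$ be a primitive linear coordinate which is constant along $m$. The angle $\theta$ turns once along $m$, so $(re^{i\theta},\psi)$ are coordinates near the core. We have $2\pi\,dx=m_1(d\theta+\lambda\,d\psi)$ for some constant $\lambda$, and $\lambda\neq0$ because $T\neq0$. Near the core,
\begin{align*}
\eta_1+i\eta_2&=e^{-i\theta}\bigl(-dr+i\sinh r\,(d\theta+\lambda\,d\psi)\bigr),\\
\Theta&=(1-\cosh r)\,d\theta-\lambda\cosh r\,d\psi .
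\end{align*}
These forms extend smoothly across $r=0$. There they equal $-d(re^{-i\theta})$ and $-\lambda\,d\psi$, so they are still a coframe.

Do this in every end. On the closed manifold $\kappa$ is positive and (\ref{e.cone}) holds everywhere. So the Reeb flow of $\eta_1$ is Anosov. This proves item 2, and Proposition~\ref{p.spin}. \hfill$\Box$

\section{Proof of Theorem~\ref{t.main} and of its corollaries}

\begin{proof}[Proof of Theorem~\ref{t.main} and Corollary~\ref{c.pieces}]
Theorem~\ref{t.framed} gives a finite cover with a framed fibration, and we may take the fibre connected. Each boundary torus injects in homology. So we can rotate the framing by a map to the circle, in such a way that its winding number $p$ relative to the normal is non-zero along each boundary circle of the fibre.

Pass to a cyclic cover $N'$ whose degree is sufficiently divisible. Each boundary torus then meets a fibre in one circle. After a homotopy, the angle of the framing on it is $2\pi(px+p's)$, with $p'$ divisible by $p$. Replacing $x$ by $x+(p'/p)s$, we see that the framing is normalized. Proposition~\ref{p.spin} gives items 2 and 3.

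Now let $N_1',\dots,N_k'$ be such covers of $N_1,\dots,N_k$. Take a connected oriented surface $P$ of positive genus, with one boundary circle for each boundary torus of the $N_i'$, and one more. Glue $P\times S^1$ to the $N_i'$ using the coordinates $(x,s)$. The result fibres over the circle and has a single boundary torus.

The framings do not depend on $s$ along the gluing tori, and $P$ has a free boundary circle. So they extend to a framing of $P\times S^1$ which does not depend on $s$. By the Poincar\'e--Hopf formula, its winding number along the free circle is non-zero when the genus of $P$ is large. Proposition~\ref{p.spin} then gives a Dehn filling with a contact Anosov flow.

The filling slope is not the $S^1$ factor, since $m_1>2\pi$. So $P\times S^1$ fills to a Seifert manifold with incompressible boundary. The JSJ pieces of the closed manifold are this Seifert manifold and the $N_i'$. This proves the corollary, and item 1 is the case $k=1$.
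\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.convergence}]
By Selberg's lemma and Theorem~\ref{t.main}, a finite index subgroup of the lattice embeds in the fundamental group of a closed manifold $M$ with a contact Anosov flow. Such a flow is skew $\RR$-covered \cite{Ba}. A finite index subgroup of $\pi_1M$ therefore acts on the leaf space of the stable foliation as an extended convergence group \cite[\S7]{Th}. This property passes to subgroups.
\end{proof}

\end{document}
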